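\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\lap}{\lessapprox}
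\newcommand{\gap}{\gtrapprox}
\newcommand{\step}[2]{\smallskip\noindent\textit{\textbf{Step #1:} #2.}}

\begin{document}
\title[Primes of the form $x^3+2y^3$]{Pointwise ergodic theorem and Goldbach's problem for primes of the form $x^3+2y^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop the circle method for Heath-Brown's primes $x^3+2y^3$, of which there are about $N^{2/3}/\log N$ up to $N$. We prove that ergodic averages along polynomial values of these primes converge almost everywhere for functions in $L^r$, $r>1$, and that every large odd integer is a sum of five such primes. Both results come from an estimate for $\Lambda(x^3+2y^3)$ against arbitrary polynomial phases. As in Fornal's work on the primes $x^2+ny^2$, the major and minor arcs are analysed on the level of ideals.
\end{abstract}

\tableofcontents

\section{Introduction}

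Bourgain \cite{Bou1} showed how the exponential sums of a set of integers govern the pointwise behaviour of ergodic averages along that set. For the primes, his work and that of Wierdl \cite{Wie} and Nair \cite{Nai} give the following. A measure-preserving system $(\mathcal X,m,T)$ is always $\sigma$-finite and invertible.

\begin{thm}
Let $P\in\ZZ[t]$ and $1<r<\infty$. For every $f\in L^r(\mathcal X)$, the averages $\frac1{\pi(N)}\sum_{p\le N}f\circ T^{P(p)}$ converge almost everywhere.
\end{thm}

Fornal \cite{For} proved the same for the primes $x^2+ny^2$. He treats them as norms of prime ideals and runs the circle method in the number field, with Hecke characters on the major arcs and Vaughan's identity for ideals on the minor arcs. His primes have positive relative density. We apply this idea to the much thinner set
\[
 \HH=\{p\text{ prime}:\ p=x^3+2y^3\text{ for some integers }x,y\ge1\},\qquad \pi_\HH(N)=|\HH\cap[1,N]|.
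\]
Heath-Brown \cite{HB1} proved that $\HH$ is infinite. To our knowledge no minor arc estimate was available for $\HH$, and it was not known whether $\sqrt2\,p$, $p\in\HH$, is equidistributed modulo one. Our first result is the pointwise ergodic theorem.

\begin{thm}\label{ergodic}
Let $P\in\ZZ[t]$ and $1<r<\infty$. For every measure-preserving system and every $f\in L^r(\mathcal X)$, the averages
\[
 A_Nf=\frac1{\pi_\HH(N)}\sum_{p\in\HH,\ p\le N}f\circ T^{P(p)}
\]
converge almost everywhere, and $\|\sup_{N\ge3}|A_Nf|\|_r\lesssim_{P,r}\|f\|_r$.
\end{thm}

The second is an analogue of Vinogradov's theorem. An asymptotic formula for the number of representations is given in \eqref{five-asymptotic}.

\begin{thm}\label{five}
Every sufficiently large odd integer is a sum of five primes from $\HH$.
\end{thm}

To state the estimate behind these theorems, write $v=(x,y)$, $F(v)=x^3+2y^3$ and $\Omega=\{v\in\RR_{>0}^2:F(v)\le1\}$. Let $\Lambda'(n)=\log n$ for prime $n$, and $\Lambda'(n)=0$ otherwise. Let $n_p$ be the number of solutions of $t^3\equiv2\pmod p$. The proportion of $v$ with $p\mid F(v)$ is $\mathsf d(p)=(1+(p-1)n_p)/p^2$. Put
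\[
 \sigma=\prod_p\Bigl(1-\frac{n_p-1}p\Bigr),\qquad \mathsf V_w=\prod_{p<w}(1-\mathsf d(p)),\qquad
 \nu_w(v)=\mathsf V_w^{-1}\one_{F(v)\text{ has no prime factor below }w}.
\]
Then $\sigma>0$, $\mathsf V_w\asymp1/\log w$, and $\nu_w$ is periodic with mean one.

\begin{thm}\label{main}
Fix $0<\kappa<1/10$. Let $X$ be large, $L=\log X$ and $z_0=2^{\lceil L^\kappa\rceil}$. On $\ZZ^2\cap X\Omega$ there is a decomposition
\[
 \Lambda'(F(v))=\sigma\nu_{z_0}(v)+E_1(v)+E_2(v)
\]
such that $\sum_v|E_1(v)|\lesssim_\kappa X^2L^{-1+3\kappa}$ and
\[
 \Bigl|\sum_{v\in XK}E_2(v)e(\Phi(v))\Bigr|\lesssim_{\kappa,k,A}X^2L^{-A}
\]
for all $A$ and $k$, all convex $K\subset\Omega$, and all $\Phi\in\RR[x,y]$ of degree at most $k$.
\end{thm}

\begin{cor}\label{equid}
For every $\epsilon>0$ one has $\pi_\HH(N)=\sigma|\Omega|\frac{N^{2/3}}{\log N}\bigl(1+O_\epsilon((\log N)^{-1+\epsilon})\bigr)$. If $\alpha$ is irrational and $P\in\ZZ[t]$ is not constant, then $\alpha P(p)$, $p\in\HH$, is equidistributed modulo one.
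\end{cor}

The constants are ineffective. We do not treat $f\in L^1$, and the method does not reach sums of three or four primes from $\HH$. The closest earlier results are these.
\begin{enumerate}
\item Heath-Brown \cite{HB1} counted prime values of $F$ in a small box, with relative error $O((\log\log X)^{-1/6})$. He and Moroz \cite{HBM} treated other cubic forms and fixed residue classes. Maynard \cite{May} treated incomplete norm forms, and Li \cite{Li} the case of small $y$. These results involve no additive twist of unbounded modulus.
\item Helfgott \cite{Hel} proved cancellation for the M\"obius function at irreducible binary cubic forms.
\item Pointwise ergodic theorems are known for thin sets of primes of Piatetski-Shapiro type (Mirek \cite{Mir}, Trojan \cite{Tro}). There membership is detected by Fourier expansion, which is not available for $\HH$.
\item Goldbach-type theorems are known for Piatetski-Shapiro primes \cite{BF}, Chebotarev classes \cite{Kan} and Fouvry--Iwaniec primes \cite{Gri}.
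\end{enumerate}

Let us describe the proof. In \cite{For}, the bilinear sums from Vaughan's identity are estimated by grouping ideals of equal norm. This is not possible here, because the two factors $a,b\in\ZZ[\theta]$, $\theta=\sqrt[3]2$, are tied by the condition that $ab$ has no $\theta^2$ term. After Cauchy--Schwarz, two such conditions give $a$ as a cross product $b_1\times b_2$ divided by an integer $D$, as in \cite{HB1}. Our main observation is that, for fixed $D$ and fixed classes of $b_1,b_2$ modulo $D$, the phase is a polynomial in six long variables. Each leading coefficient of $\Phi$ occurs in it, multiplied by $\pm D^{2k}$, as the coefficient of a mixed monomial. Weyl's inequality and an average over $D$ then force $\Phi$ onto a major arc, with only logarithmic losses.

The available Type I and Type II ranges leave small gaps, which produce $E_1$. We make the gaps so narrow that $E_1$ is $r$-th power summable over lacunary scales, for any given $r>1$.

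Several other ideas are borrowed. The use of inverse theorems for Type I and Type II sums follows Green and Tao \cite{GT1}. The Buchstab iteration is Harman's \cite{Har}. Subtracting a Type I approximant from a bilinear coefficient, and comparing with the set of all ideals, come from \cite{HB1}. Weights like $\nu_w$ were used in ergodic theory in \cite{KMTT}, and the large values argument in Section \ref{s7} is Bourgain's \cite{Bou2}.

\subsection{Structure of paper}
Section \ref{s2} collects notation and quoted results. Sections \ref{s3} and \ref{s4} treat the major and minor arcs, and Section \ref{s5} proves Theorem \ref{main}. Corollary \ref{equid} and Theorem \ref{ergodic} are proved in Section \ref{s6}, and Theorem \ref{five} in Section \ref{s7}. Appendix \ref{app} lists the facts about $\mathbb Q(\sqrt[3]2)$ that we use.

\section{Number theory tools}\label{s2}

\subsection{Number theory notation}
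\begin{enumerate}
\item Besides $L$ and $z_0$ we use
\[
 H=\exp(L^{3\kappa}),\qquad z=X^{1/2}H^{-2},\qquad \mathcal I=[XH,\,X^{3/2}/H].
\]
\item $A\lesssim B$ means $A=O(B)$, and $A\lap B$ means $A\le L^{O(1)}B$. The exponent may depend on $\kappa$, on degrees of polynomials, and on the exponents implicit in the hypotheses. We write $A\lesssim BL^{-\infty}$ if $A\lesssim_CBL^{-C}$ for every $C$.
\item $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\ZZ$. The norm $\|f\|_{BV}$ is the supremum of $|f|$ plus the total variation of $f$. The mean of a periodic function on $\ZZ^2$ is $\EE[\cdot]$. The letter $K$ denotes a convex subset of $(0,1]^2$.
\item $\KK=\mathbb Q(\theta)$ and $\OO=\ZZ[\theta]$. Gothic letters are nonzero ideals, on which $\mu,\Lambda,\tau$ and the convolution $*$ have their usual meanings. We put $\fn_v=(x+y\theta)$, so that $N\fn_v=|F(v)|$.
\item $\rho_w(\fn)$ is the indicator that $N\fn$ has no prime factor below $w$, and $\rho=\rho_{z_0}$. Ideals with $\rho(\fn)=1$ are \emph{rough}. A rough ideal is \emph{very rough} if all its prime factors have norm at least $z$, and $\rho^*$ is the indicator of this property.
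\item $\Gamma_\fd=\{v\in\ZZ^2:x+y\theta\in\fd\}$. This lattice has index $i(\fd)$ dividing $N\fd$, and $u_\fd$ is a shortest nonzero vector in it. We call $\fd$ \emph{cyclic} if $\OO/\fd$ is a cyclic group. In that case $i(\fd)=N\fd$.
\end{enumerate}

\subsection{Essential arithmetic tools}
The number of ideals of norm at most $R$ is $\mathsf rR+O(R^{2/3})$, where $\mathsf r$ is the residue of $\zeta_\KK$ at $1$. For fixed $j$ we have the divisor bounds (see \cite[\S4]{HB1})
\begin{equation}\label{divisor}
 \sum_{0<|v|\le R}\tau(\fn_v)^j\lesssim R^2(\log2R)^{O_j(1)},\qquad \sum_{N\fn\le R}\tau(\fn)^j\lesssim R(\log 2R)^{O_j(1)}.
\end{equation}
By Cauchy--Schwarz, a set of $\delta X^2$ points $v\in(0,X]^2$ therefore contributes $\lap\delta^{1/2}X^2$ to any sum whose terms are $\lap\tau(\fn_v)^j$. In particular we may always discard the imprimitive $v$ for which $\fn_v$ is rough, since there are $O(X^2/z_0)$ of them.

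\begin{lem}\label{lattice}
Any coset of a finite index subgroup $\Gamma'\subset\Gamma_\fd$ has
\[
 X^2|K|/[\ZZ^2:\Gamma']+O(X/|u_\fd|+1)
\]
points in $XK$. For $R\le X^2$ one has
\[
 \sum_{N\fd\le R}\Bigl(\frac X{|u_\fd|}+1\Bigr)\lap XR^{1/2},\qquad \sum_{N\fd\le R}\frac1{i(\fd)}\lap1.
\]
\end{lem}

\begin{proof}
Let $u,u'$ be a reduced basis of $\Gamma'$, with $|u_\fd|\le|u|\le|u'|$. If $|u'|\le X$, then $O(X/|u|)$ fundamental cells meet the boundary of $XK$. Otherwise the count and the main term are both $O(X/|u|+1)$.

Next, $|u_\fd|\lesssim R^{1/2}$ and $\fd\mid\fn_{u_\fd}$, so the first sum is bounded by \eqref{divisor}. By pigeonholing, $\Gamma_\fd$ has at least $X^2/i(\fd)$ nonzero points in $[-2X,2X]^2$. Summing over $\fd$ and using \eqref{divisor} bounds the second sum.
\end{proof}

\begin{lem}\label{truncation}
Let $2\le w\le\exp(L^{1-\kappa})$ and $r_0=\lceil L^{\kappa/2}\rceil$. Consider the squarefree ideals dividing $\prod_{p<w}p$, and let $\mathcal E_w$ be the set of those with norm at most $w^{3r_0}$. Then
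\[
 \rho_w(\fn)=\sum_{\fe\in\mathcal E_w,\ \fe\mid\fn}\mu(\fe)+O(2^{-r_0}\tau(\fn)^2),
\]
and the sum of $1/i(\fe)$ over the omitted ideals is $O(L^{-\infty})$. The norms in $\mathcal E_w$ are $X^{o(1)}$, and they are at most $H^{1/2}$ if $w=z_0$.
\end{lem}

\begin{proof}
An omitted ideal has more than $r_0$ prime factors. So either the formula is exact or $\tau(\fn)>2^{r_0}$. The index $i$ is multiplicative on ideals with coprime norms. A prime $p$ has at most $7$ nontrivial squarefree divisors, each with $i\ge p$ and at most three prime factors. Hence the omitted sum is at most $2^{-r_0}\prod_{p<w}(1+56/p)$.
\end{proof}

We quote Weyl's inequality in inverse form.

\begin{lem}\label{weyl}
Let $\Psi(m)=\sum_j\gamma_jm^j$ be a real polynomial of degree at most $k$ in $d$ variables. Let $0<\delta<1/2$ and $M\ge1$. The following hold with $C=C(k,d)$.
\begin{enumerate}
\item If the sum of $e(\Psi)$ over the integer points of a convex subset of $[-M,M]^d$ has modulus at least $\delta M^d$, then there is a positive integer $q\le\delta^{-C}$ with $\|q\gamma_j\|\le\delta^{-C}M^{-|j|}$ for all $j\ne0$.
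\item Suppose that $M\ge\delta^{-C}$, $\epsilon\le\delta^C$, and $\|\Psi(m)\|\le\epsilon$ for at least $\delta M^d$ integer points of $[-M,M]^d$. Then there is a positive integer $q\le\delta^{-C}$ with $\|q\gamma_j\|\le\epsilon\delta^{-C}M^{-|j|}$ for all $j\ne0$.
\end{enumerate}
\end{lem}

For cubes these are the two propositions of \cite[\S2]{GT2}, in the case of equal sides. A convex set is reduced to a cube by cutting it into cubes of side $c\delta M$.

Hecke characters and their complexity are defined in Appendix \ref{app}. The next result is Mitsui's prime ideal theorem \cite{Mit}. See also \cite[\S9]{HB1}.

\begin{prop}\label{mitsui}
For all $A,B$ and every Hecke character $\chi$ of complexity at most $(\log R)^B$,
\[
 \sum_{N\fp\le R}\chi(\fp)=\one_{\chi=1}\int_2^R\frac{dt}{\log t}+O_{A,B}\bigl(R(\log R)^{-A}\bigr).
\]
\end{prop}

\section{Major arc analysis}\label{s3}

We begin with the model. Put $\mathsf W=\mathsf r\prod_{p<z_0}\prod_{\fp\mid p}(1-1/N\fp)$.

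\begin{prop}\label{model}
Let $2\le w\le\exp(L^{1-\kappa})$, and let $\pi:\ZZ^2\to\mathbb C$ satisfy $|\pi|\le1$ and have period $q\lap1$. Then
\begin{equation}\label{model-ap}
 \sum_{v\in XK}\nu_w(v)\pi(v)=X^2|K|\,\EE[\nu_w\pi]+O(X^2L^{-\infty}).
\end{equation}
Moreover $\mathsf V_{z_0}/\mathsf W=\sigma+O(L^{-\infty})$, and for $X^{1/2}\le R\le X^3$,
\begin{equation}\label{rough-count}
 \sum_{N\fn\le R}\rho(\fn)=\mathsf WR+O(RL^{-\infty}).
\end{equation}
\end{prop}

\begin{proof}
Insert Lemma \ref{truncation}. Count the points of each $\Gamma_\fe$ in each class modulo $q$ by Lemma \ref{lattice}, and complete the sum over $\fe$ in the main term. This gives \eqref{model-ap}. Counting the ideals divisible by $\fe$ gives \eqref{rough-count} in the same way.

The prime ideal theorem and the Euler product for $\zeta_\KK/\zeta$ show that $\mathsf W=(1+O(L^{-\infty}))\prod_{p<z_0}(1-1/p)$. Since $1-\mathsf d(p)=(1-1/p)(1-(n_p-1)/p)$, the remaining claim follows.
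\end{proof}

Let $P^+(\fc)$ be the largest norm of a prime factor of $\fc$, with $P^+(\OO)=1$.

\begin{defi}
Let $\beta$ be supported on rough ideals of norm at most $X^3$, with $|\beta|\lap1$.
\begin{enumerate}
\item $\beta$ is \emph{tame} if for each rough $\fc$ there is a function $f_\fc$ with $\|f_\fc\|_{BV}\lap1$ such that $\beta(\fc\fp)=f_\fc(N\fp)$ for all rough primes $\fp$ with $N\fp>P^+(\fc)$.
\item $\beta$ is \emph{balanced} if $\sum_{N\fb\le R}\beta(\fb)\chi(\fb)\lesssim RL^{-\infty}$ for all $R$ and all Hecke characters $\chi$ of complexity $\lap1$, including the trivial one.
\end{enumerate}
\end{defi}

Tameness is preserved under multiplication by $\log N\fb$, and under restriction of $N\fb$ to an interval.

\begin{prop}\label{balance}
Let $\beta$ be tame and supported on norms in $\mathcal I$. There is a function $\psi$ supported on $\mathcal I$, with $\|\psi\|_{BV}\lap1$, such that $\beta^\flat(\fb)=\beta(\fb)-\psi(N\fb)\rho(\fb)$ is balanced.
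\end{prop}

\begin{proof}
We may take $f_\fc(u)=0$ unless $u\ge z_0$, $u>P^+(\fc)$ and $uN\fc\in\mathcal I$. We may also assume $R\in\mathcal I$. Only $O(R/z_0)$ rough ideals of norm at most $R$ are divisible by a product of two primes of equal norm. Write each other $\fb$ as $\fc\fp$, with $\fp$ its prime factor of largest norm.

Apply Proposition \ref{mitsui} and partial summation to the sum over $\fp$. This is permitted because $\log(R/N\fc)\gtrsim L^\kappa$ whenever that sum is nonempty. Primes of norm at least $z_0$ that are not rough have degree at least two, and are negligible. We obtain
\[
 \sum_{N\fb\le R}\beta(\fb)\chi(\fb)=\one_{\chi=1}\mathsf W\int_0^R\psi(t)\,dt+O(RL^{-\infty}),\qquad
 \psi(t)=\frac1{\mathsf W}\sum_{\fc}\frac{f_\fc(t/N\fc)}{N\fc\,\log(t/N\fc)}.
\]
Clearly $\|\psi\|_{BV}\lap1$. The function $\psi(N\fb)\rho(\fb)$ is itself tame, so its sums against nontrivial $\chi$ are $O(RL^{-\infty})$. By \eqref{rough-count}, its sum against the trivial character is $\mathsf W\int_0^R\psi+O(RL^{-\infty})$.
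\end{proof}

Identify $b_0+b_1\theta+b_2\theta^2$ with a vector in $\ZZ^3$. Let $\mathcal F$ be the fundamental cone of Appendix \ref{app}, and let $\mathcal B_V$ be the set of primitive vectors $b\in\mathcal F$ with $V<Nb\le2V$. We write $\beta(b)$ for the value of $\beta$ at the ideal $(b)$.

\begin{prop}\label{major-elements}
Let $\beta$ be balanced, $X\le V\le X^{3/2}$ and $S=V^{1/3}$. Let $\xi\in\TT^3$ satisfy $\|q\xi_j\|\lap1/S$ for all $j$ and some positive integer $q\lap1$. Then for every cube $\mathcal C$,
\[
 \sum_{b\in\mathcal B_V\cap\mathcal C}\beta(b)e(b\cdot\xi)\lesssim S^3L^{-\infty}.
\]
\end{prop}

\begin{proof}
Suppose that the sum is $\gap S^3$. There are $O(S^3/z_0)$ rough imprimitive $b$, so we may drop primitivity. Split into classes modulo $q$ and smooth the boundary of the region. We find a class $b^\circ$, coprime to $q$, with
\[
 \Bigl|\sum_{b\equiv b^\circ\,(q)}\beta(b)g(b/S)\Bigr|\gap S^3.
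\]
Here $g$ is supported in the interior of $\mathcal F\cap\{1<N<2\}$, and its derivatives of order at most $10$ are $\lap1$.

Each ideal has one generator in $\mathcal F$. So $\one_{b\equiv b^\circ}g(b/S)$ is a smooth function of $N\fb/V$ and of the class of $\fb=(b)$ in the compact group $G_q$ of Appendix \ref{app}. Expand it in characters of $G_q$ as $\sum_\chi g_\chi(N\fb/V)\chi(\fb)$. Integration by parts gives $\|g_\chi\|_{C^1}\lap(1+|t|+|h|)^{-4}$, where $t,h$ are the archimedean parameters of $\chi$. Hence some $\chi$ of complexity $\lap1$ contributes $\gap V$. Partial summation now contradicts the assumption that $\beta$ is balanced.
\end{proof}

\section{Minor arc analysis}\label{s4}

Call $\Phi=\sum_j\gamma_jv^j$ \emph{major} if there is a positive integer $q\lap1$ with $\|q\gamma_j\|\lap X^{-|j|}$ for all $j\ne0$. Write $\Phi_k$ for the homogeneous part of degree $k$. Let $(f_i)$ be a family of functions on $\ZZ^2\cap(0,X]^2$ with $\sum_{i,v}|f_i(v)|\lap X^2$. We say that $\Phi$ \emph{correlates} with the family if, for some convex sets $K_i$,
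\[
 \sum_i\Bigl|\sum_{v\in XK_i}f_i(v)e(\Phi(v))\Bigr|\gap X^2.
\]

\begin{lem}\label{lowering}
Suppose that for every $k\ge1$, each correlating $\Phi$ of degree at most $k$ has $\Phi_k$ major. Then every correlating polynomial is major. Moreover, if some polynomial correlates, then so does a linear phase $c\cdot v/q$ with $c\in\ZZ^2$ and $q\lap1$.
\end{lem}

\begin{proof}
Let $\Phi=\Phi'+\Phi''$ correlate, with $\Phi'$ major. On $(0,X]^2$, the function $e(\Phi')$ is the product of a $q$-periodic function and a function with Lipschitz constant $\lap1/X$. Cut $(0,1]^2$ into squares of side $L^{-C}$, with $C$ so large that the second factor can be frozen on each square. Expand the first factor in characters. By pigeonholing, $\Phi''+c\cdot v/q$ correlates for some $c$.

Taking $\Phi'=\Phi_k$ proves the first claim by induction on $k$, the case $k=1$ being the hypothesis. Taking $\Phi'=\Phi$ proves the second.
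\end{proof}

\subsection{Type I sums}

\begin{lem}\label{lattice-inverse}
Every polynomial that correlates with the family $(\one_{\Gamma_\fd})$, $N\fd\le X^2H^{-1/2}$, is major. So is every polynomial that correlates with $\nu_w$, where $2\le w\le\exp(L^{1-\kappa})$.
\end{lem}

\begin{proof}
The second claim follows from the first and Lemma \ref{truncation}. For the first, by Lemma \ref{lowering} it is enough to show that $\Phi_k$ is major when $\deg\Phi\le k$.

The points of $\Gamma_\fd$ in $(0,X]^2$ lie on $O(1+X|u_\fd|/i(\fd))$ lines parallel to $u_\fd$, with $O(X/|u_\fd|)$ points on each. By Lemma \ref{lattice}, the ideals with $i(\fd)>X|u_\fd|$ contribute $\lap X^2H^{-1/4}$ and can be discarded. Each remaining sum is $O(X^2/i(\fd))$, and $\sum1/i(\fd)\lap1$. Dyadic pigeonholing thus gives $I$, $U$ and a set $\mathcal D$ of $\gap I$ ideals such that
\[
 i(\fd)\asymp I,\qquad |u_\fd|\asymp U,\qquad \Bigl|\sum_{v\in\Gamma_\fd\cap XK_\fd}e(\Phi(v))\Bigr|\gap X^2/I\qquad(\fd\in\mathcal D).
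\]
Note that $U\lesssim I^{1/2}\lesssim XH^{-1/4}$.

For each $\fd\in\mathcal D$, some line carries a sum of size $\gap X/U$. Along that line the coefficient of degree $k$ is $\Phi_k(u_\fd)$. By Lemma \ref{weyl}(1), after shrinking $\mathcal D$ there is one $q\lap1$ with
\[
 \|q\Phi_k(u_\fd)\|\lap(U/X)^k\qquad(\fd\in\mathcal D).
\]
Let $\mathcal U=\{u_\fd:\fd\in\mathcal D\}$. By \eqref{divisor},
\[
 I\lap\sum_{u\in\mathcal U}\tau(\fn_u)\lap|\mathcal U|^{1/2}U.
\]
Since $|\mathcal U|\lesssim U^2\lesssim I$, this shows that $|\mathcal U|\gap U^2$ and $I\lap U^2$.

If $U$ exceeds a sufficiently large power of $L$, Lemma \ref{weyl}(2) applies to $q\Phi_k$ and shows that $\Phi_k$ is major. Otherwise $I\lap1$. Fix $\fd\in\mathcal D$ and write $\one_{\Gamma_\fd}$ as an average of characters $e(c\cdot v/i(\fd))$. Lemma \ref{weyl}(1) in two variables shows that some $\Phi+c\cdot v/i(\fd)$ is major. Hence $\Phi$ is major.
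\end{proof}

\begin{thm}\label{typeI}
For polynomials $\Phi$ of bounded degree and arbitrary convex sets $K_\fa$,
\[
 \sum_{N\fa\le X^2/H}\rho(\fa)\Bigl|\sum_{v\in XK_\fa}\rho(\fn_v)\Bigl(\one_{\fa\mid\fn_v}-\frac1{N\fa}\Bigr)e(\Phi(v))\Bigr|\lesssim X^2L^{-\infty}.
\]
\end{thm}

\begin{proof}
Suppose that the left side is $\gap X^2$. The rough ideals that are not cyclic divide $\fn_v$ only for imprimitive $v$, and they satisfy $\sum1/N\fa\lesssim L/z_0$. So we may assume that $\fa$ is cyclic. By Lemma \ref{truncation}, $\Phi$ correlates with the family
\[
 f_{\fa,\fe}=\one_{\Gamma_{\fa\fe}}-\frac1{N\fa}\one_{\Gamma_\fe},\qquad\fe\in\mathcal E_{z_0}.
\]
The products $\fa\fe$ are distinct and have norm at most $X^2H^{-1/2}$, and $\sum1/N\fa\lesssim L$. Hence any polynomial correlating with this family correlates with the family in Lemma \ref{lattice-inverse}, and is major. By Lemma \ref{lowering}, some $c\cdot v/q$ with $q\lap1$ correlates with $(f_{\fa,\fe})$.

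However, $N\fa$ is coprime to $qN\fe$. By the Chinese remainder theorem, $f_{\fa,\fe}$ has mean zero on every class modulo $q$. By Lemma \ref{lattice}, its sum over the part of such a class in a convex set is $O(X/|u_{\fa\fe}|+1+X/N\fa)$. The total of these errors is $\lap X^2H^{-1/4}$, a contradiction.
\end{proof}

\subsection{Type II sums}

\begin{thm}\label{typeII}
Let $\alpha$ be supported on rough ideals, with $|\alpha|\lap1$. Let $\beta$ be balanced and supported on norms in $\mathcal I$. For polynomials $\Phi$ of bounded degree,
\[
 \sum_{v\in XK}(\alpha*\beta)(\fn_v)e(\Phi(v))\lesssim X^2L^{-\infty}.
\]
\end{thm}

\begin{proof}
Suppose not. We may assume that $|\alpha|,|\beta|\le1$ and that $\beta$ is supported on norms in $(V,2V]$, where $XH/2\le V\le X^{3/2}/H$. Put
\[
 S=V^{1/3},\qquad Y=X/S,\qquad D_0=V/X,\qquad M=S/D_0=Y/S.
\]
Then $D_0\gtrsim H$, $M\gtrsim H^{2/3}$ and $D_0^4M^6=X^2$. In Steps 1--4, $\Phi$ is any polynomial of degree at most $k$ that correlates with $(\alpha*\beta)(\fn_v)$.

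\step{1}{Passing to elements}
By \eqref{divisor} we may replace $\one_K$ by a function $\omega$ with $|\omega|\le1$ and Lipschitz constant $\lap1$, supported on points $\xi\in[0,1]^2$ with $|\xi|\gap1$. Put $\phi(x+y\theta)=\omega(v/X)e(\Phi(v))$.

The coefficient of $\theta^2$ in $ab$ is $\tilde a\cdot b$, where $\tilde a$ is $a$ with its three coordinates reversed. If $a$ or $b$ is imprimitive, then so is $ab$, and such terms are negligible. Therefore
\[
 \sum_{a\text{ primitive}}\Bigl|\sum_{b\in\mathcal B_V,\ \tilde a\cdot b=0}\beta(b)\phi(ab)\Bigr|\gap X^2.
\]
Here $|b|\asymp S$, and $\phi(ab)\ne0$ forces $Y\lap|a|\lesssim Y$.

\step{2}{The cross product}
For nonzero $a\in\OO$ let
\[
 \Sigma(a)=\sum_{\substack{b_1,b_2\in\mathcal B_V,\ \tilde a\cdot b_1=\tilde a\cdot b_2=0\\ b_1\times b_2\in\ZZ\tilde a}}\beta(b_1)\phi(ab_1)\overline{\beta(b_2)\phi(ab_2)}.
\]
If the coordinates of $a$ have greatest common divisor $g$, the last summation condition is equivalent to $b_1\times b_2\equiv0\pmod g$. For primitive $b_1,b_2$ this says that $b_2\equiv\lambda b_1\pmod g$ for a unit $\lambda$ modulo $g$, which is an equivalence relation. So $\Sigma(a)\ge0$ for all $a$. For primitive $a$, $\Sigma(a)$ is the squared modulus of the inner sum in Step 1. Cauchy--Schwarz gives
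\[
 \sum_{a\neq0}\Sigma(a)\gap X^4/Y^3=D_0X^2.
\]
Let $\Sigma_D$ be the part of this sum with $b_1\times b_2=D\tilde a$. It vanishes unless $|D|\lap S^2/Y=D_0$, and $\Sigma_{-D}=\overline{\Sigma_D}$.

We claim that $\Sigma_D\lesssim X^2$ for every $D$, including $D=0$. There are $O(S^3)$ choices of $b_1$. The lattice $b_1^\perp$ has covolume $\asymp S$ and a basis of vectors of length $O(S)$. As $Y\ge S$, there are $O(Y^2/S)$ choices of $a$. Then $b_2$ is determined modulo $\ZZ b_1$, which leaves $O(1)$ choices. The total is $O(S^2Y^2)=O(X^2)$.

It follows that there is a set $\mathcal D$ of $\gap D_0$ positive integers $D$ with $D_0\lap D\lap D_0$ and $|\Sigma_D|\gap X^2$.

\step{3}{Removing the weights}
Let $D\in\mathcal D$. Then $\Sigma_D$ is a sum over pairs with $b_1\times b_2\equiv0\pmod D$, in which $a$ is defined by $\tilde a=(b_1\times b_2)/D$. These pairs occupy at most $D^4$ pairs of classes modulo $D$, so there are $\lap D_0^4M^6=X^2$ of them.

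The point $ab_i/X$ is $S^3/(DX)$ times a fixed polynomial in $(b_1/S,b_2/S)$, and $S^3/(DX)\lap1$. So $\omega(ab_1/X)\overline{\omega(ab_2/X)}$ has Lipschitz constant $\lap1/S$. Cut the ranges of $b_1,b_2$ into cubes of side $SL^{-C}$, freeze this weight, and pigeonhole. After shrinking $\mathcal D$, we find cubes $\mathcal C_1,\mathcal C_2$ such that the functions $\beta_i=\beta\one_{\mathcal B_V\cap\mathcal C_i}$ satisfy
\begin{equation}\label{key}
 \Bigl|\sum_{b_1\times b_2\equiv0\,(D)}\beta_1(b_1)\overline{\beta_2(b_2)}\,e\bigl(\Phi(ab_1)-\Phi(ab_2)\bigr)\Bigr|\gap X^2\qquad(D\in\mathcal D).
\end{equation}

\step{4}{The leading coefficients are major}
Let $k\ge1$. For each $D\in\mathcal D$, some pair of classes $b_i=c_i+Dm_i$ contributes $\gap M^6$ to \eqref{key}. Here $c_i\in[0,D)^3$ and $|m_i|\lap M$. The phase is a polynomial $\Psi(m_1,m_2)$ of degree at most $3k$. Two applications of Cauchy--Schwarz remove $\beta_1,\beta_2$ and give
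\[
 \sum_{m_1,m_1',m_2,m_2'}e\bigl(\Psi(m_1,m_2)-\Psi(m_1',m_2)-\Psi(m_1,m_2')+\Psi(m_1',m_2')\bigr)\gap M^{12},
\]
where the sum runs over a cube of side $\lap M$. A monomial involving both $m_1$ and $m_2$ has the same coefficient in this phase as in $\Psi$.

The part of $\Psi$ of degree $3k$ is $D^{2k}(\Phi_k(a'm_1)-\Phi_k(a'm_2))$, where $\tilde a'=m_1\times m_2$. It does not depend on $c_1,c_2$. For $m_1=(u,0,0)$ and $m_2=(0,s,t)$ we have $a'=u(s-t\theta)$, and it equals
\[
 D^{2k}\bigl(u^{2k}\Phi_k(s,-t)-u^k\Phi_k(-2t^2,s^2)\bigr).
\]
So if $\gamma$ is the coefficient of $x^jy^{k-j}$ in $\Phi$, then the mixed monomial $u^{2k}s^jt^{k-j}$ has coefficient $\pm D^{2k}\gamma$.

By Lemma \ref{weyl}(1) and pigeonholing, there is $q\lap1$ such that $\|qD^{2k}\gamma\|\lap M^{-3k}$ for $\gap D_0$ values of $D$. Both $M$ and $D_0$ exceed every power of $L$, so Lemma \ref{weyl}(2) applies in the variable $D$. It gives $q'\lap1$ with
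\[
 \|q'\gamma\|\lap M^{-3k}D_0^{-2k}=X^{-k}.
\]
Thus $\Phi_k$ is major. By Lemma \ref{lowering}, we may from now on assume that $\Phi(v)=c\cdot v/q$ with $q\lap1$.

\step{5}{Rational linear phases}
The phase in \eqref{key} now depends only on $b_1,b_2$ modulo $Dq$. Each class of one variable is paired with at most $Dq^3$ classes of the other. Apply $2|AB|\le|A|^2+|B|^2$ and sum over $D$. For $i=1$ or $i=2$ we get
\[
 \sum_{D\in\mathcal D}\ \sum_{c'\bmod Dq}\Bigl|\sum_{b\equiv c'\,(Dq)}\beta_i(b)\Bigr|^2\gap X^2=S^3D_0M^3.
\]
Expand the square. For a suitable $M_1\lap M$, the left side is at most $\int_{\TT^3}|\widehat{\beta_i}|^2\mathcal K$, where
\[
 \mathcal K(\xi)=\sum_{D\in\mathcal D}\prod_{j=1}^3\Bigl|\sum_{|h|\le M_1}e(Dqh\xi_j)\Bigr|\lap D_0M^3.
\]
We have $\int|\widehat{\beta_i}|^2\lesssim S^3$. So for large $C$, the set $\mathfrak M=\{\mathcal K\ge L^{-C}D_0M^3\}$ satisfies $\int_{\mathfrak M}|\widehat{\beta_i}|^2\gap S^3$.

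If $\xi\in\mathfrak M$, then $\max_j\|Dq\xi_j\|\lap1/M$ for $\gap D_0$ values of $D$. Lemma \ref{weyl}(2) gives $q'\lap1$ with $\max_j\|q'\xi_j\|\lap1/(MD_0)=1/S$. Hence $|\mathfrak M|\lap S^{-3}$, and $|\widehat{\beta_i}(\xi)|\gap S^3$ for some such $\xi$. This contradicts Proposition \ref{major-elements}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

Put $Z=X^3L^{-6}$ and $\eta=L^{-1+3\kappa}=(\log H)/L$. There are $O(X^2L^{-4})$ points with $F(v)<Z$, and we put their contribution into $E_1$. On the other points, $\Lambda'(F(v))=(\Lambda\rho^*)(\fn_v)$ with $O(X^{3/2})$ exceptions, which also go into $E_1$. All identities below concern ideals with $Z\le N\fn\le X^3$.

\step{1}{Vaughan's identity}
Let $\mu_1,\Lambda_1$ be the restrictions of $\mu\rho^*,\Lambda\rho^*$ to norms at most $X$, and let $\mu_2,\Lambda_2$ be their restrictions to larger norms. Since $\rho^*$ is completely multiplicative, Vaughan's identity gives
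\begin{equation}\label{vaughan}
 \Lambda\rho^*=(\log N)\,(\mu_1*\rho^*)-(\mu_1\log N)*\rho^*-(\mu_1*\Lambda_1)*\rho^*+(\mu_2*\rho^*)*\Lambda_2.
\end{equation}
A very rough ideal of norm at most $X^3$ has at most six prime factors. So every factor in \eqref{vaughan} is tame: when the largest prime varies, it is a sum of $O(1)$ terms that are monotone in the norm of that prime.

Split $\mu_1*\Lambda_1$ at norm $X$. Its part with larger norms is supported on norms at most $X^2$. That part of the third term, and the whole fourth term, are therefore sums over factorizations in which both factors have norm at least $XL^{-6}$.

At most one of the two factors has norm in $\mathcal I$. The terms in which one does have the form
\begin{equation}\label{formII}
 \alpha*\beta,\qquad |\alpha|\lap\rho,\quad\beta\text{ tame and supported on norms in }\mathcal I.
\end{equation}
The other terms total $O(L)$. They are supported on the set $\mathcal X_1$ of very rough ideals having a divisor with norm in
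\[
 \mathcal J=[XL^{-6},XH]\cup[X^{3/2}/H,X^{3/2}].
\]
What is left of \eqref{vaughan} consists of three terms $\gamma*\rho^*$, one of them multiplied by $\log N$. In each, $\gamma$ is tame, is $O(L)$, and is supported on very rough ideals of norm at most $X$.

\step{2}{Buchstab's identity}
Let $\mu_z$ be the restriction of $\mu$ to rough ideals whose prime factors all have norm below $z$. Then $\gamma*\rho^*=\gamma*\mu_z*\rho$. Order the prime ideals by norm, breaking ties arbitrarily. Consider a term $\gamma(\fm)\mu_z(\fd)$, where $\fd=\fp_1\cdots\fp_s$ and $\fp_1\succ\dots\succ\fp_s$.

The terms with $N(\fm\fd)<XH$ give $\gamma'*\rho$. Here $\gamma'$ is supported on rough ideals of norm below $XH$, and $|\gamma'|\lap1$ because $\fm\fd$ determines $\fm$ and $\fd$.

For each other term, let $j\ge1$ be minimal such that $\fb=\fm\fp_1\cdots\fp_j$ has norm at least $XH$. Then $N\fb<XHz$, so $N\fb\in\mathcal I$. The sum over $\fp_{j+1},\fp_{j+2},\dots$ collapses by M\"obius inversion. These terms therefore total
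\[
 \sum_{\fa\fb=\fn}\beta(\fb)\rho(\fa)\one_{\fa\text{ has no prime factor }\prec\,\fp(\fb)}.
\]
Here $\fp(\fb)$ is the least prime factor of $\fb$, and
\[
 \beta(\fb)=(\gamma*\mu_z)(\fb)\,\one_{N\fp(\fb)<z}\,\one_{XH\le N\fb<XH\,N\fp(\fb)}.
\]

To separate the variables, cover $[z_0,z)$ by $\lap1$ cells $[z_l,z_{l+1})$, where $z_l=z_0(1+\Delta)^l$ and $\Delta=L^{-C_0}$. The absolute constant $C_0$ is chosen in Step 3. When $N\fp(\fb)$ is in the $l$-th cell, replace the condition on $\fa$ by the condition that $\fa$ has no prime factor of norm below $z_l$.

Each cell now gives a term of the form \eqref{formII}. Indeed, $\beta$ vanishes on primes, and varying the largest prime of a composite $\fb$ does not change $\fp(\fb)$. So the restriction of $\beta$ to a cell is tame. The factor $\log N\fn=\log N\fa+\log N\fb$ splits such a term into two terms of the same form.

The error made in all three terms is $O(L\tau(\fn))$. It is supported on the set $\mathcal X_2$ of rough ideals having two distinct prime factors with norms below $z$ in the same cell.

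\step{3}{The exceptional sets}
Let $\mathcal E$ be the total error, so that $|\mathcal E|\lesssim L\one_{\mathcal X_1}+L\tau\one_{\mathcal X_2}$. We claim that
\begin{equation}\label{error}
 \sum_{\substack{v\in X\Omega\\F(v)\ge Z}}|\mathcal E(\fn_v)|\lesssim\eta X^2,\qquad \sum_{Z\le N\fn\le R}|\mathcal E(\fn)|\lesssim\eta R\quad(Z\le R\le X^3).
\end{equation}
In the first sum we may assume that $v$ is primitive, so that all divisors of $\fn_v$ are cyclic.

The sum of $1/N(\fp\fp')$ over pairs in a common cell is $O(\Delta L)$. By Lemma \ref{lattice}, $\mathcal X_2$ thus contains $O(\Delta LX^2)$ of the $\fn_v$. It contains $O(\Delta LR)$ ideals of norm at most $R$. By \eqref{divisor}, its contribution is acceptable if $C_0$ is large.

The upper bound sieve \cite[Ch.~6]{IK} shows that there are $O(R'/L)$ very rough ideals of norm at most $R'$, for $R'\ge X^{1/2}$. Hence
\[
 \sum_{N\fd\in\mathcal J}\frac{\rho^*(\fd)}{N\fd}\lesssim\eta.
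\]
Applying the same sieve bound to $\fn/\fd$ gives the second estimate in \eqref{error}.

For the first estimate, let $\fd$ be cyclic and very rough, with $N\fd\in\mathcal J$. If $l\le X^{1/20}$ is squarefree, then $l$ is coprime to $N\fd$. By Lemma \ref{lattice}, the number of $v\in\Gamma_\fd\cap(0,X]^2$ with $l\mid F(v)$ is
\[
 \frac{X^2}{N\fd}\prod_{p\mid l}\mathsf d(p)+O\bigl(l^2(X/|u_\fd|+1)\bigr).
\]
Summed over $l$ and $\fd$, these errors are $\lap X^{3/20+7/4}=X^{19/10}$. Sieving by the primes below $X^{1/1000}$ shows that $\fn_v\in\mathcal X_1$ for $O(\eta X^2/L)$ points $v$. This proves \eqref{error}.

\step{4}{Applying the Type I and Type II estimates}
Apply Proposition \ref{balance} to each term \eqref{formII}. Its unbalanced part is
\[
 \rho(\fn)\sum_{\fa\mid\fn}\alpha(\fa)\psi(N\fn/N\fa),
\]
in which $N\fa\le X^2/H$. Collecting these parts and the terms $\gamma'*\rho$, we obtain
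\begin{equation}\label{decomposition}
 (\Lambda\rho^*)(\fn)=\rho(\fn)\sum_{\fa\mid\fn}\lambda_\fa(N\fn)+\sum_i(\alpha_i*\beta_i^\flat)(\fn)+\mathcal E(\fn).
\end{equation}
There are $\lap1$ indices $i$, and each pair $\alpha_i,\beta_i^\flat$ satisfies the hypotheses of Theorem \ref{typeII}. The function $\lambda_\fa$ is supported on $[Z,X^3]$, has $\|\lambda_\fa\|_{BV}\lap1$, and vanishes unless $\fa$ is rough and $N\fa\le X^2/H$.

Put $c(t)=\sum_\fa\lambda_\fa(t)/N\fa$, so that $\|c\|_{BV}\lap1$. For $F(v)\ge Z$ define
\[
 E_2(v)=\rho(\fn_v)\Bigl(\sum_{\fa\mid\fn_v}\lambda_\fa(F(v))-c(F(v))\Bigr)+\sum_i(\alpha_i*\beta_i^\flat)(\fn_v),
\]
and let $E_2(v)=0$ otherwise. A function of bounded variation is a superposition of indicators of half-lines. The conditions $F(v)\le t$ and $F(v)<t$ define convex subsets of the positive quadrant. So Theorems \ref{typeI} and \ref{typeII} give the required bound for $E_2$.

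\step{5}{Identifying the main term}
We have $c(F(v))\rho(\fn_v)=\mathsf V_{z_0}c(F(v))\nu_{z_0}(v)$. In view of \eqref{error} and Proposition \ref{model}, it remains to show that
\begin{equation}\label{constant}
 \sum_{v\in X\Omega,\ F(v)\ge Z}\nu_{z_0}(v)\,|\mathsf Wc(F(v))-1|\lesssim\eta X^2.
\end{equation}
Cut $[Z,X^3]$ into intervals $J$ of length $\asymp X^3L^{-C}$, with left endpoints $t_J$. Sum \eqref{decomposition} over \emph{all} ideals with norm in $J$. The left side is $|J|+O(X^3L^{-\infty})$ by the prime ideal theorem. The first term on the right is $\mathsf W\int_Jc+O(X^3L^{-\infty})$ by \eqref{rough-count}. The second is $O(X^3L^{-\infty})$ because the $\beta_i^\flat$ are balanced. Therefore
\[
 |J|\sup_J|\mathsf Wc-1|\le\sum_{N\fn\in J}|\mathcal E(\fn)|+\mathsf W|J|\operatorname{Var}_J(c)+O(X^3L^{-\infty}).
\]
By \eqref{model-ap}, the points with $F(v)\in J$ have $\nu_{z_0}$-mass $O(|J|t_J^{-1/3})$. So the left side of \eqref{constant} is
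\[
 \lesssim\sum_{Z\le N\fn\le X^3}\frac{|\mathcal E(\fn)|}{(N\fn)^{1/3}}+X^2L^{2-C}\|c\|_{BV}+X^2L^{-\infty}.
\]
For large $C$ this is $O(\eta X^2)$, by \eqref{error} and dyadic summation. \qed

\section{Proof of Theorem \ref{ergodic}}\label{s6}

We may assume that $P$ is not constant. Let $G=P\circ F$ and $\ell=\deg G$. The coefficient of $x^\ell$ in $G$ is the leading coefficient $c_P$ of $P$. For a weight $W$ on $\ZZ^2$, put
\[
 \mathcal A_X[W]f=X^{-2}\sum_{v\in X\Omega}W(v)\,f\circ T^{G(v)}.
\]

\subsection{A Fourier approximant for the model}
The multiplier of $\mathcal A_X[\nu_w]$ is $m_{X,w}(\alpha)=X^{-2}\sum_{v\in X\Omega}\nu_w(v)e(\alpha G(v))$. For reduced fractions $a/q$ and real $\beta$, define
\[
 g_w(a/q)=\EE[\nu_w\,e(aG/q)],\qquad I_X(\beta)=\int_\Omega e(\beta G(X\xi))\,d\xi.
\]

\begin{lem}\label{multiplier}
For every $A$ there is $B$ with the following property. Let $Q$ be the power of two in $[L^B,2L^B)$, and let $2\le w\le\exp(L^{1-\kappa})$. Then
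\begin{equation}\label{approximant}
 m_{X,w}(\alpha)=\sum_{q\le Q}\sum_{\substack{a\bmod q\\(a,q)=1}}g_w\Bigl(\frac aq\Bigr)I_X\Bigl(\alpha-\frac aq\Bigr)\one_{|\alpha-a/q|\le QX^{-\ell}}+O(L^{-A}).
\end{equation}
There is $c=c(P)>0$ such that $|g_w(a/q)|\lesssim q^{-c}$ uniformly in $w$. If $w>q$, then $g_w(a/q)$ equals the mean $g(a/q)$ of $e(aG(v)/q)$ over the $v$ with $(F(v),q)=1$. Finally,
\begin{equation}\label{oscillatory}
 \bigl|I_X(\beta)-|\Omega|\bigr|\lesssim X^\ell|\beta|,\qquad|I_X(\beta)|\lesssim(X^\ell|\beta|)^{-1/\ell}.
\end{equation}
\end{lem}

\begin{proof}
If $|m_{X,w}(\alpha)|\ge L^{-A}$, then $\alpha G$ is major by Lemma \ref{lattice-inverse}. The coefficient $\alpha c_P$ of $x^\ell$ then places $\alpha$ on one of the arcs in \eqref{approximant}, provided that $B$ is large. The arcs are disjoint. On the arc around $a/q$, cut $\Omega$ into squares of side $L^{-C}$ and apply \eqref{model-ap}. This proves \eqref{approximant}.

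By the Chinese remainder theorem, $g_w(a/q)$ is a product over the prime powers $p^j$ exactly dividing $q$. This gives the claim for $w>q$. Each factor is the mean of some $e(a'G/p^j)$ with $p\nmid a'$, possibly conditioned on $p\nmid F(v)$. The function $\one_{p\nmid F}=\sum_{\fe\mid p}\mu(\fe)\one_{\Gamma_\fe}$ is a combination of additive characters with total coefficient mass at most $8$. Apply Lemma \ref{weyl}(1) with $M=p^j$ to the coefficient $a'c_P/p^j$ of $x^\ell$. It bounds each factor by $O(p^{-2cj})$ for some $c>0$, so the product is $O(q^{-c})$.

The first bound in \eqref{oscillatory} is trivial. The second is van der Corput's lemma in the first variable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equid}]
Take $N=X^3$. Each prime equals $F(v)$ for $O(1)$ points $v\in\NN^2$. The form $F$ has no nontrivial rational automorphism. So by \cite[Theorem 8]{HB2}, only $O(N^{52/79+\epsilon})$ integers up to $N$ have two representations, and $52/79<2/3$. Also $\log F(v)=3L+O(\log L)$ when $Z\le F(v)\le X^3$.

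Theorem \ref{main} with $\Phi=0$ and \eqref{model-ap} now give the formula for $\pi_\HH(N)$. They also show that
\begin{equation}\label{unweight}
 A_{X^3}=\frac1{|\Omega|}\mathcal A_X[\nu_{z_0}]+\frac1{\sigma|\Omega|}\mathcal A_X[E_2]+\mathcal R_X,
\end{equation}
where $\mathcal R_X$ is a combination of powers of $T$ with total coefficient mass $O(L^{-1+3\kappa})$.

Hence the mean of $e(\alpha P(p))$ over $\HH\cap[1,N]$ is $m_{X,z_0}(\alpha)/|\Omega|+o(1)$. Let $\alpha$ be irrational. If it lies on arcs of \eqref{approximant} for a sequence of $X\to\infty$, then the denominators $q$ tend to infinity. So $m_{X,z_0}(\alpha)\to0$, and Weyl's criterion applies.
\end{proof}

\subsection{The multi-frequency estimate}
Fix a smooth $\varphi$ supported in $[-1,1]$ and equal to $1$ near $0$. We quote two results.
\begin{enumerate}
\item Bourgain's lemma \cite[\S4]{Bou1}: if $\Theta\subset\TT$ is $\delta$-separated, then
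\[
 \Bigl\|\sup_{2^{-j}\le\delta/10}\Bigl|\sum_{\vartheta\in\Theta}\bigl(\varphi(2^j(\cdot-\vartheta))\hat f\,\bigr)^\vee\Bigr|\Bigr\|_{\ell^2(\ZZ)}\lesssim\log^2(2|\Theta|)\,\|f\|_{\ell^2(\ZZ)}.
\]
\item The polynomial maximal theorem in several variables \cite{MT}: the operator $f\mapsto\sup_{X\ge1}\mathcal A_X[1]|f|$ is bounded on $L^r(\mathcal X)$ for $1<r\le\infty$.
\end{enumerate}

Fix $\lambda>1$, and let $\DD$ be the set of sufficiently large powers of $\lambda$. Put $W_1=\nu_2=1$ and $W_s=\nu_{2^s}-\nu_{2^{s-1}}$ for $s\ge2$. Let $\DD_s=\{X\in\DD:2^s\le z_0\}$, where $z_0=z_0(X)$. Then $L\gtrsim s$ on $\DD_s$, and
\begin{equation}\label{telescope}
 \mathcal A_X[\nu_{z_0}]=\sum_{s\ge1}\one_{X\in\DD_s}\mathcal A_X[W_s].
\end{equation}

\begin{prop}\label{pieces}
Let $1<r<\infty$ and $f\in L^r(\mathcal X)$. For each $s$, $\mathcal A_X[W_s]f$ converges almost everywhere as $X\to\infty$ in $\DD$, and
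\[
 \Bigl\|\sup_{X\in\DD_s}|\mathcal A_X[W_s]f|\Bigr\|_r\lesssim s^{-2}\|f\|_r.
\]
\end{prop}

\begin{proof}
Since $|W_s|\lesssim s$, the maximal operator has norm $O(s)$ on every $L^{r'}$ with $r'>1$. By interpolation and density, it is enough to take $r=2$ and prove convergence together with the bound $O_A(s^{1-A})$ for every $A$.

Let $m_X$ be the multiplier of $\mathcal A_X[W_s]$, and put $g^{(s)}(a/q)=\EE[W_s\,e(aG/q)]$. By Lemma \ref{multiplier}, $g^{(s)}(a/q)$ is $O(q^{-c})$ and vanishes for $q<2^{s-1}$. Let $2^{j(X)}$ be the least power of two exceeding $X^\ell$, and define
\[
 \tilde m_X(\alpha)=|\Omega|\sum_{t:\,2^t\le Q}\ \sum_{\substack{a/q\\2^{t-1}<q\le2^t}}g^{(s)}(a/q)\,\varphi\bigl(2^{j(X)}(\alpha-a/q)\bigr).
\]
On the arc around $a/q$, by \eqref{approximant} and \eqref{oscillatory},
\[
 |m_X(\alpha)-\tilde m_X(\alpha)|\lesssim|g^{(s)}(a/q)|\min(u,u^{-1/\ell})+L^{-A},\qquad u=X^\ell|\alpha-a/q|.
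\]
Off the arcs the difference is $O(L^{-A})$. The arcs in the $t$-th block have radius at most $4^{-t}/10$. So for fixed $\alpha$ and $t$, only one fraction occurs as $X$ varies. Thus
\[
 \sum_{X\in\DD_s}|m_X(\alpha)-\tilde m_X(\alpha)|^2\lesssim\sum_{t\ge s-1}2^{-2ct}+\sum_{X\in\DD_s}L^{-2A}\lesssim s^{1-2A}.
\]
By the spectral theorem, we may replace $m_X$ by $\tilde m_X$ in both claims.

On $\ZZ$, apply Bourgain's lemma to the $t$-th block and to the function with Fourier transform $\sum_{a/q}g^{(s)}(a/q)\one_{|\alpha-a/q|\le4^{-t}/10}\hat f(\alpha)$. The maximal operator of this block has norm $O((1+t)^22^{-ct})$. The kernels are summable, so Calder\'on's principle transfers this bound to $\mathcal X$. Summing over $t\ge s-1$ proves the maximal estimate.

The term belonging to one fraction $a/q$ is a smooth ergodic average twisted by a character of period $q$. It converges almost everywhere, by Birkhoff's theorem for $T^{\pm q}$. The block estimates control the tail in $t$ uniformly in $X$, and convergence follows.
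\end{proof}

We now finish the proof of Theorem \ref{ergodic}. Choose $\kappa$ with $(1-3\kappa)r>1$, and consider the three terms in \eqref{unweight} along $\DD$. By \eqref{telescope} and Proposition \ref{pieces}, the first converges almost everywhere and obeys the maximal inequality.

By Theorem \ref{main} with $\Phi=\alpha G$, the operator $\mathcal A_X[E_2]$ has norm $O(L^{-\infty})$ on $L^2$. It has norm $O(1)$ on $L^1$ and $L^\infty$, hence norm $O(L^{-2})$ on $L^r$. Since $L\asymp j$ for $X=\lambda^j$,
\[
 \sum_{X\in\DD}\bigl(\|\mathcal A_X[E_2]f\|_r^r+\|\mathcal R_Xf\|_r^r\bigr)\lesssim\sum_{j\ge1}j^{-(1-3\kappa)r}\|f\|_r^r\lesssim\|f\|_r^r.
\]
So the other two terms tend to zero almost everywhere and obey the maximal inequality.

Finally, let $f\ge0$ and $X^3\le N\le(\lambda X)^3$. Corollary \ref{equid} gives
\[
 (\lambda^{-2}-o(1))A_{X^3}f\le A_Nf\le(\lambda^2+o(1))A_{(\lambda X)^3}f.
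\]
This yields the full maximal inequality. For $\lambda=2^{1/j}$, all the sets $\DD$ contain the large powers of two, so the limits along them agree. Letting $j\to\infty$ gives convergence along all $N$. \qed

\section{Proof of Theorem \ref{five}}\label{s7}

Take $P(t)=t$, $\kappa=1/100$, $X=n^{1/3}$, and $A=20$ in Lemma \ref{multiplier}. Put
\[
 f(\alpha)=X^{-2}\sum_{v\in X\Omega}\Lambda'(F(v))e(\alpha F(v)),\qquad h=\sigma m_{X,z_0},\qquad w=\exp(L^{1-\kappa}).
\]
By Theorem \ref{main}, $\|f-h\|_\infty\lesssim L^{-1+3\kappa}$. The multipliers $m_{X,z_0}$ and $m_{X,w}$ have the same main term $m^*$ in \eqref{approximant}.

\step{1}{The major arcs}
Here $I_X(\beta)=I(X^3\beta)$, where
\[
 I(u)=\tfrac23|\Omega|\int_0^1t^{-1/3}e(ut)\,dt\lesssim(1+|u|)^{-2/3}.
\]
The bound for cubic Gauss sums and $\mathsf d(p)\le3/p$ give $g(a/p)\lesssim1/p$. If $p\ne3$ and $j\ge2$, averaging over the dilations $v\mapsto(1+tp^{j-1})v$ shows that $g(a/p^j)=0$. The dilations by $1+t3^{j-2}$ show that $g(a/3^j)=0$ for $j\ge3$. Hence $g(a/q)\lesssim_\epsilon q^{-1+\epsilon}$, and
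\begin{equation}\label{majorLp}
 \int_\TT|m^*|^{9/4}\lesssim X^{-3}.
\end{equation}

\step{2}{A restriction estimate}
Vaughan \cite{Vau} proved that $\int_\TT|\sum_{x\le X}e(\alpha x^3)|^8\,d\alpha\lesssim X^5$. Our weights are $O(L)$, so counting solutions and applying Cauchy--Schwarz gives
\begin{equation}\label{L4}
 \int_\TT|f|^4+\int_\TT|h|^4\lesssim L^4X^{-3}.
\end{equation}
Let $\delta\ge L^{-6}$ and $\mathfrak S_\delta=\{|f|>\delta\}$. The points with $F(v)<w$ contribute $O(X^{-1})$ to $f$. At all other points, $\Lambda'(F(v))\lesssim L^\kappa\nu_w(v)$. Integrate $f$ against $\one_{\mathfrak S_\delta}\bar f/|f|$ and apply Cauchy--Schwarz in $v$. Using \eqref{majorLp} and H\"older's inequality, we get
\[
 \delta^2|\mathfrak S_\delta|^2\lesssim L^\kappa\iint_{\mathfrak S_\delta\times\mathfrak S_\delta}|m_{X,w}(\alpha-\alpha')|\,d\alpha\,d\alpha'
 \lesssim L^\kappa\bigl(L^{-20}|\mathfrak S_\delta|^2+X^{-4/3}|\mathfrak S_\delta|^{14/9}\bigr).
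\]
Thus $|\mathfrak S_\delta|\lesssim L^{9\kappa/4}\delta^{-9/2}X^{-3}$. On the set where $|f|\le L^{-6}$ we use \eqref{L4}. Together these give
\[
 \int_\TT|f|^{19/4}\lesssim L^{9\kappa/4}X^{-3}.
\]
The same argument, with $\nu_{z_0}$ as the majorant, gives $\int_\TT|h|^{19/4}\lesssim X^{-3}$. Consequently
\[
 \int_\TT|f-h|^5\le\|f-h\|_\infty^{1/4}\int_\TT|f-h|^{19/4}\lesssim L^{-1/4+3\kappa}X^{-3}=o(X^{-3}).
\]

\step{3}{The asymptotic formula}
By \eqref{approximant}, \eqref{majorLp} and \eqref{L4}, we also have $\int|h-\sigma m^*|^5=o(X^{-3})$ and $\int|m^*|^5\lesssim X^{-3}$. By H\"older's inequality, we may replace $f$ by $\sigma m^*$ in $\int f(\alpha)^5e(-n\alpha)\,d\alpha$, with error $o(X^{-3})$. The resulting singular series and singular integral converge absolutely, by Step 1. The integral $\int I(u)^5e(-u)\,du$ is a fivefold convolution evaluated at $1$. We obtain
\begin{equation}\label{five-asymptotic}
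 \sum_{\substack{v_1,\dots,v_5\in\NN^2\\F(v_1)+\dots+F(v_5)=n}}\ \prod_{i=1}^5\Lambda'(F(v_i))
 =\Bigl(\frac{\bigl(\frac23\sigma|\Omega|\,\Gamma(\frac23)\bigr)^5}{\Gamma(\frac{10}3)}\,\mathfrak S(n)+o(1)\Bigr)n^{7/3},
\end{equation}
where
\[
 \mathfrak S(n)=\sum_{q\ge1}\sum_{\substack{a\bmod q\\(a,q)=1}}g(a/q)^5e(-an/q)=\prod_p\mathfrak s_p(n),\qquad\mathfrak s_p(n)=1+O(p^{-4}).
\]

\step{4}{The singular series}
Let $q_p=p$ for $p\ne3$, and $q_3=9$. Then $\mathfrak s_p(n)/q_p$ is the probability that $F(v_1)+\dots+F(v_5)\equiv n\pmod{q_p}$, where the $v_i$ are independent and uniform among the classes with $p\nmid F(v_i)$.

For $p=2$ this is positive because $n$ is odd. For odd $p$, the available values of $F$ include $\pm1$ and $\pm2$. Sums of five of these cover all classes modulo $9$, which settles $p=3$. For $p\ge5$ the values also include the nonzero cubes, so there are at least $\max(4,(p-1)/3)$ of them. By the Cauchy--Davenport theorem, their fivefold sums cover all classes modulo $p$.

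Each $\mathfrak s_p(n)$ is therefore positive, and it takes only finitely many values. Hence $\mathfrak S(n)\gtrsim1$ for odd $n$, and Theorem \ref{five} follows from \eqref{five-asymptotic}. \qed

\appendix
\section{The field $\mathbb Q(\sqrt[3]2)$}\label{app}

\begin{enumerate}
\item The ring of integers is $\OO=\ZZ[\theta]$. It has class number one, and its units are $\pm\epsilon_0^j$ with $\epsilon_0=1+\theta+\theta^2$. Only $2$ and $3$ ramify.
\item We view $b\in\KK$ as a real number and write $b'$ for a complex conjugate embedding, so that $Nb=b|b'|^2$. Every nonzero ideal has exactly one generator in the cone
\[
 \mathcal F=\{b\in\KK\otimes\RR:\ Nb>0,\ 1\le b/(Nb)^{1/3}<\epsilon_0\}.
\]
For $b\in\mathcal F$, both embeddings and the Euclidean length of $b$ are $\asymp(Nb)^{1/3}$.
\item For $x,y>0$ one has $x+y\theta\asymp F(v)^{1/3}$. So each ideal equals $\fn_v$ for $O(1)$ points $v\in\NN^2$.
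\item If $v$ is primitive, then $y$ is invertible modulo $\fn_v$, and $\theta$ is congruent to an integer. Hence $\fn_v$ and all its divisors are cyclic. A rough ideal that is not cyclic is divisible by an ideal of norm $p^2$ or $p^3$ dividing $p$, for some prime $p\ge z_0$.
\item For $q\ge1$ let
\[
 G_q=\bigl((\OO/q)^\times\times\{\xi\in\KK\otimes\RR:|N\xi|=1\}\bigr)/\OO^\times.
\]
This is a compact abelian Lie group of dimension two. An ideal $(b)$ coprime to $q$ determines the point $(b,b/|Nb|^{1/3})$ of $G_q$. By a \emph{Hecke character} modulo $q$ we mean a character of $G_q$. It has the form
\[
 \chi((b))=\chi_0(b)\,(\operatorname{sgn}b)^j\,\bigl(|b|/|Nb|^{1/3}\bigr)^{it}\,(b'/|b'|)^h,
\]
where $\chi_0$ is a character of $(\OO/q)^\times$, $j\in\{0,1\}$ and $h\in\ZZ$. For given $\chi_0,j,h$, the admissible $t$ lie in one coset of $(2\pi/\log\epsilon_0)\ZZ$. The \emph{complexity} of $\chi$ is $q+|t|+|h|$.
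\end{enumerate}

\begin{thebibliography}{KMTT}
\bibitem[BF]{BF} A. Balog and J. Friedlander, \emph{A hybrid of theorems of Vinogradov and Piatetski-Shapiro}, Pacific J. Math. 156 (1992).
\bibitem[Bou1]{Bou1} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem[Bou2]{Bou2} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. 67 (1989).
\bibitem[For]{For} J. Fornal, \emph{Pointwise ergodic theorem along primes of the form $x^2+ny^2$}, arXiv:2508.15466.
\bibitem[GT1]{GT1} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
\bibitem[GT2]{GT2} B. Green and T. Tao, \emph{On the quantitative distribution of polynomial nilsequences -- erratum}, Ann. of Math. 179 (2014); arXiv:1311.6170.
\bibitem[Gri]{Gri} L. Grimmelt, \emph{Vinogradov's theorem with Fouvry--Iwaniec primes}, Algebra Number Theory 16 (2022).
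\bibitem[Har]{Har} G. Harman, \emph{Prime-detecting sieves}, Princeton University Press, 2007.
\bibitem[HB1]{HB1} D. R. Heath-Brown, \emph{Primes represented by $x^3+2y^3$}, Acta Math. 186 (2001).
\bibitem[HB2]{HB2} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem[HBM]{HBM} D. R. Heath-Brown and B. Z. Moroz, \emph{Primes represented by binary cubic forms}, Proc. London Math. Soc. 84 (2002); \emph{On the representation of primes by cubic polynomials in two variables}, ibid. 88 (2004).
\bibitem[Hel]{Hel} H. A. Helfgott, \emph{The parity problem for irreducible cubic forms}, arXiv:math/0501177.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.
\bibitem[Kan]{Kan} D. M. Kane, \emph{An asymptotic for the number of solutions to linear equations in prime numbers from specified Chebotarev classes}, Int. J. Number Theory 9 (2013).
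\bibitem[KMTT]{KMTT} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes}, arXiv:2409.10510.
\bibitem[Li]{Li} X. Li, \emph{Prime values of a sparse polynomial sequence}, arXiv:2111.05403.
\bibitem[May]{May} J. Maynard, \emph{Primes represented by incomplete norm forms}, Forum Math. Pi 8 (2020).
\bibitem[Mir]{Mir} M. Mirek, \emph{$\ell^p(\ZZ)$-boundedness of discrete maximal functions along thin subsets of primes and pointwise ergodic theorems}, arXiv:1401.1361.
\bibitem[MT]{MT} M. Mirek and B. Trojan, \emph{Discrete maximal functions in higher dimensions and applications to ergodic theory}, Amer. J. Math. 138 (2016).
\bibitem[Mit]{Mit} T. Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. 26 (1956).
\bibitem[Nai]{Nai} R. Nair, \emph{On polynomials in primes and J. Bourgain's circle method approach to ergodic theorems II}, Studia Math. 105 (1993).
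\bibitem[Tro]{Tro} B. Trojan, \emph{Pointwise ergodic theorems for some thin subsets of primes}, arXiv:1803.05692.
\bibitem[Vau]{Vau} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. 365 (1986).
\bibitem[Wie]{Wie} M. Wierdl, \emph{Pointwise ergodic theorem along the prime numbers}, Israel J. Math. 64 (1988).
\end{thebibliography}
\end{document}
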